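# Non-existence of three-dimensional Helmholtz jets

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the plane, and under axial symmetry, a nozzle emits a steady ideal jet that becomes uniform downstream. We prove that this fails in three dimensions. For a generic small deformation of a circular pipe there is no such jet. For a sufficiently thin hole in a plane wall, every steady jet must spread with a definite opening angle. Neither theorem assumes that the solution is small, symmetric or energy minimizing. We also give an obstruction for injection into a moving stream.

## 1. Introduction

### Known results

Alt, Caffarelli and Friedman solved the jet problem for general asymmetric plane nozzles [1], for axially symmetric nozzles [2], and for two fluids [3]. Cheng and Gu recently proved uniqueness for the problem of [1], see [6]. Friedman [8] solved the problem of injection from a slot into a stream and asked for more general geometries. Cheng and Du [5] then treated oblique slots. There are now axially symmetric theories with vorticity and compressibility [4, 12], and a regularity theory under helical symmetry [7].

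All of these results use a symmetry that provides a stream function. Real nozzles and cooling holes need not have one. Without symmetry one faces a Bernoulli problem of Neumann type, for which even basic regularity theory is missing [13]. To my knowledge, it was not known whether the three-dimensional jet problem is solvable in general. Experiments and formal approximations suggest that non-circular jets keep deforming [9, 15, 17], but they cannot exclude an exact solution.

We show that the problem is not solvable in general, already when the surrounding fluid is at rest.

### The problem

Write $X=(x,z)\in\mathbb R^2\times\mathbb R$, with polar coordinates $(r,\theta)$ for $x$. Let $N\subset\{z<0\}$ be a container with mouth $A\subset\{z=0\}$, rim $\partial A$ and wall $\Sigma=\partial N\setminus\bar A$. A **jet** consists of an open set $J\subset\{z>0\}$ and a potential $\varphi$ with the following properties.

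- **(J1)** $\Omega=N\cup A\cup J$ is a domain, $\bar J\cap\{z=0\}=\bar A$, and $S=\partial J\cap\{z>0\}$ is a $C^1$ surface with $J$ on one side.
- **(J2)** $\varphi\in C(\bar\Omega)$ is harmonic in $\Omega$. The velocity $u=\nabla\varphi$ is bounded, is continuous up to $S\cup\Sigma$, and satisfies
$$u\cdot n=0\ \text{ on }S\cup\Sigma,\qquad |u|=1\ \text{ on }S.$$
- **(J3)** $\varphi$ is bounded below in $J$. This excludes a second jet arriving from infinity.

It is a **Helmholtz jet** if, for some unit vector $e$ with $e\cdot e_3>0$, we have $u\to e$ at infinity in $J$, and $J$ is $C^1$-asymptotic to a half-cylinder with axis $e$ and bounded connected $C^1$ cross-section. The direction and the cross-section are unknown. This is the downstream condition of [1, 2], and it implies (J3).

### Nearly circular pipes

Let $\mathcal H$ be the space of $\eta\in C^4(S^1\times(-\infty,0])$ that vanish for $z\le-1$, and put
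$$N(\eta)=\{z<0,\ r<1+\eta(\theta,z)\}.$$
For these nozzles we impose the usual inflow and detachment conditions: $u\to Ue_3$ as $z\to-\infty$ for some unknown $U$, and $u$ is continuous up to the rim with $u_3>0$ there.

For $m\ge2$, let $G_m(r,z)e^{im\theta}$ be the bounded harmonic function in the cylinder $\mathcal C=\{r<1\}$ with
$$\partial_rG_m(1,z)=1\quad(z<0),\qquad G_m(1,z)=0\quad(z>0).$$
It exists by the Lax–Milgram theorem, after subtracting a cut-off of $r^m/m$. By the maximum principle, $G_m(1,z)>0$ for $z<0$. With $\eta_m(z)$ the $m$-th Fourier coefficient of $\eta$, set
$$\Lambda_m(\eta)=\int_{-1}^0G_m(1,z)\,\eta_m''(z)\,dz .$$

**Theorem 1.** *Let $\eta\in\mathcal H$ satisfy $\Lambda_m(\eta)\ne0$ for some $m\ge2$. There is $\varepsilon_0>0$ such that no nozzle $N(\varepsilon\tilde\eta)$ with $0<\varepsilon<\varepsilon_0$ and $\|\tilde\eta-\eta\|_{\mathcal H}<\varepsilon_0$ admits a Helmholtz jet.*

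The hypothesis holds outside a closed subspace of infinite codimension. For example, let $\eta=\alpha(z)f(\theta)$ with $\alpha\not\equiv0$ convex. The hypothesis then holds unless $f$ is a combination of $1,\cos\theta,\sin\theta$, that is, unless the sections remain circles to first order.

### Holes in a plane wall

Now let $N=\{z<0\}$, let $A$ be a bounded open Lipschitz set, and require $u\to0$ at infinity in $N$. Put
$$R=\operatorname{diam}A,\qquad H=|A|/\operatorname{cap}\bar A,$$
where $\operatorname{cap}$ is Newtonian capacity in $\mathbb R^3$ for the kernel $1/|X|$.

**Theorem 2.** *There are absolute constants $\delta,c>0$ with the following property. Suppose that $|A\cap B|\le\delta|B|$ for every disc $B$ of radius $\delta H$. Then no jet from $A$ is contained, outside a bounded set, in a circular cone of half-angle less than $cH/R$. In particular, $A$ admits no Helmholtz jet.*

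**Corollary.** *Let $\gamma$ be a finite union of regular $C^1$ arcs and let $b>0$. Suppose that $A$ lies within distance $\varepsilon$ of $\gamma$, that $|A|\ge b\varepsilon$, and that $\varepsilon<\varepsilon_0(\gamma,b)$. Then every jet from $A$ has opening angle at least $c(\gamma,b)\,\varepsilon\log(1/\varepsilon)$. In particular, a convex hole whose ratio of diameter to width exceeds an absolute constant admits no Helmholtz jet.*

*Proof.* The potential of arclength on $\gamma$ is at least $c\log(1/\varepsilon)$ on $\bar A$. Hence $\operatorname{cap}\bar A\le C/\log(1/\varepsilon)$ and $H\ge c\varepsilon\log(1/\varepsilon)$. A disc of radius $\ell\ge\varepsilon$ meets $A$ in area at most $C\varepsilon\ell$, so Theorem 2 applies. If $A$ is convex with $R=1$, take for $\gamma$ a diameter, for $\varepsilon$ the largest distance from it, and $b=1/2$. ∎

Section 5 treats a moving outer stream. I do not construct spreading jets, and their existence remains open.

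The proofs use multipliers of Rellich–Pohozaev type and the edge-suction integral of thin-wing theory. Testing a positive divergence-free tensor with a Monge–Ampère solution is Serre's idea [16].

## 2. Conservation laws

Define the pressure and the momentum tensor by
$$p=\tfrac12(1-|u|^2),\qquad T=u\otimes u+pI .$$
Then $\operatorname{div}u=0$ and $\operatorname{div}T=0$ in $\Omega$. We have $Tn=0$ on $S$ and $Tn=pn$ on $\Sigma$. Also
$$Tu=(1-p)u,\qquad \operatorname{tr}T=1+p,\qquad \det T=p^2(1-p).$$
For a function $a$ and a vector field $b$ with sufficient decay,
$$\int_Ju\cdot\nabla a=-\int_Aau_3,\qquad \int_JT:\nabla b=-\int_Ab\cdot Te_3. \tag{1}$$
These follow by cutting off near $z=0$ and using dominated convergence, so no regularity at the rim is needed.

For a unit vector $e$ put
$$w=u-e,\qquad h=1-u\cdot e=p+\tfrac12|w|^2,\qquad F=u-Te=hu-pe .$$
The field $F$ is divergence free and tangent to $S$.

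By Peano's theorem, every point of $S$ lies on a streamline in $S$. This curve has unit speed, and $\varphi$ increases along it at unit rate. By (J3) it has finite length when followed backwards, so it starts on the rim.

## 3. Proof of Theorem 1

Suppose that $\varepsilon_j\to0$, that $\eta_j\to\eta$ in $\mathcal H$, and that each $N(\varepsilon_j\eta_j)$ has a Helmholtz jet. We show that $\Lambda_m(\eta)=0$ for all $m\ge2$. We drop the index $j$. Constants do not depend on it, and $o(\cdot)$ refers to $j\to\infty$. Put
$$\lambda=\varepsilon+|1-U|+|e-e_3|,\qquad s=e\cdot X .$$
The subscript $\perp$ denotes projection orthogonal to $e$. The main task is to prove that an arbitrary solution is governed by the linearized problem.

### Step 1. One-sided bounds

**Lemma 3.** *Let $f\in C(\bar\Omega)\cap C^2(\Omega)$ be bounded and $C^1$ up to $\Sigma$, and let $\kappa>0$. Suppose that $f\le0$ on $S$, that $\Delta f\ge-\kappa\mathbf 1_{[-2,0]}(z)$ in $\Omega$, and that $\partial_nf\le\kappa\mathbf 1_{[-2,0]}(z)$ on $\Sigma$. Then*
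$$f\le C\kappa(1+|X|)^{-2}\quad\text{in }\Omega\cap\{z\ge-3\}.$$

*Proof.* Let $\mu=\sup_Af^+$. Extended by zero, $f^+$ is subharmonic in $\{z>0\}$. Hence $f^+\le\mu\omega$ there, where $\omega\le C(1+|X|)^{-2}$ is the harmonic measure of the disc $\{r<2\}$. Fix $Z>1$ with $\omega\le1/2$ on $\{z=Z\}$.

Consider the barrier $B=\beta(z)\rho(r)+\psi(z)$, with smooth functions chosen as follows:

- $0\le\beta\in C_c^\infty(-3,1)$ equals $1$ on $[-2,0]$;
- $\rho\ge0$ equals $r^2$ for $r\le2$ and is constant for $r\ge3$;
- $\psi$ is concave, $\psi'=-1$ for $z\le-4$, $\psi(Z)=0$, and $-\psi''$ is large on $[-3,1]$.

For $z\le Z$ we have $B\ge0$ and $\Delta B\le-\mathbf 1_{[-2,0]}$. For small $\varepsilon$ we have $\partial_nB\ge\mathbf 1_{[-2,0]}$ on $\Sigma$. Also $B\to\infty$ upstream. The maximum principle and Hopf's lemma give $f\le\mu/2+\kappa B$ in $\Omega\cap\{z<Z\}$. Thus $\mu\le C\kappa$, and the lemma follows. ∎

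On the wall, $\partial_n|u|^2=-2u\cdot\nabla_un$. This is at most $C\varepsilon|u|^2$, and it is nonpositive for $z\le-1$. Apply the lemma to $|u|^2-1$, with $\kappa=C\varepsilon\sup_{N\cap\{z\ge-1\}}|u|^2$. Absorbing the supremum gives
$$h^-\le p^-\le C\varepsilon(1+|X|)^{-2}\quad\text{in }\Omega\cap\{z\ge-3\}. \tag{2}$$

The limiting cross-section has area $\pi U$, so $U>0$. The balance of vertical momentum is $\pi U\,e\cdot e_3-\frac\pi2(1+U^2)+\int_\Sigma pn_3=0$. Equivalently,
$$\frac\pi2\Big((1-U)^2+U|e-e_3|^2\Big)=\int_\Sigma p\,n_3 . \tag{3}$$
The right side is $O(\varepsilon)$, so $\lambda\to0$.

Let $v=\varphi-s$, so that $\nabla v=w$. It has two opposite monotonicity properties:
$$u\cdot\nabla v=\tfrac12|w|^2\ge0\ \text{ on }S,\qquad \partial_ev=-h\le p^-\ \text{ in }\Omega. \tag{4}$$
Surface streamlines cannot return to the rim, since $u_3>0$ there, so they run to infinity. Along them $v$ increases. Along a ray in $J$ parallel to $e$, (2) and (4) show that $v$ has a limit in $[-\infty,\infty)$. The oscillation of $v$ over far cross-sections tends to zero. Hence $v$ has a finite limit at infinity in $J$, which we normalize to be $0$. Then $v\le0$ on $S$.

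For $z\le-1$, separation of variables shows that $\varphi-Uz$ is bounded. Interpolate with a cut-off in $z$ between $\varphi-Uz$ for $z\le-2$ and $v$ for $z\ge-1$. Since $\partial_nv=-e\cdot n=O(\lambda)$ on $\Sigma$, Lemma 3 applies with $\kappa=C\lambda$. It gives
$$v\le C\lambda(1+|X|)^{-2}\quad\text{in }\Omega\cap\{z\ge-3\}. \tag{5}$$

### Step 2. The disturbance energy is $o(\lambda)$

On each section $\{z=t\}$ of the nozzle with $-3\le t\le0$, conservation of mass gives $\int(1-u_3)=O(\lambda)$. Since $1-u_3=p+\frac12|u-e_3|^2$, (2) yields
$$\int_{z=t}\big(|p|+|w|^2+|h|+|1-u_3|+|F|\big)\le C\lambda . \tag{6}$$
In particular, $\nabla v$ is bounded on $A$ and tends to zero in $L^2(A)$. If $\bar v$ is the mean of $v$ over $A$, it follows that $\sup_A|v-\bar v|\to0$.

Direct computation gives
$$\begin{aligned}
\operatorname{div}(vu)&=|w|^2-h,&\operatorname{div}(vF)&=\tfrac12h|w|^2,\\
\operatorname{div}(sF)&=\tfrac12|w|^2-h^2,\qquad&\operatorname{div}(TX_\perp+2vu)&=|w_\perp|^2+|w|^2 .
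\end{aligned}\tag{7}$$
The flux of $F$ along the jet is constant and tends to zero, so it vanishes. In particular $\int_AF_3=0$, and none of the four fields in (7) has flux at downstream infinity.

Put $W=\int_J|w|^2$ and $K=\int_J|h|$. The fourth identity shows that $W<\infty$. The first, together with (2), shows that $K<\infty$. Integrating the first three identities and using (6), we get
$$\int_Jh=W+\int_Avu_3=W+\pi U\bar v+o(\lambda), \tag{8}$$
$$\int_Jh|w|^2=-2\int_A(v-\bar v)F_3=o(\lambda), \tag{9}$$
$$W=2\int_Jh^2-2\int_AsF_3=2\int_Jh^2+O(\lambda^2). \tag{10}$$

Taking $a=\pi/2-\arctan s$ in (1) gives $\int_J(1-h)/(1+s^2)\le C$. Hence $\int_Jh^-\le C\varepsilon(1+K)$, by (2). Since $\bar v\le C\lambda$ by (5), equation (8) gives $K\le2W+C\lambda$. By (2) and (9),
$$\int_J|h||w|^2\le o(\lambda)+C\varepsilon W .$$
Since $|h|\le|w|$, the Cauchy–Schwarz inequality gives
$$\int_Jh^2\le K^{1/2}\Big(\int_J|h||w|^2\Big)^{1/2}=o(1)(W+\lambda).$$
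Now (10) and (8) yield
$$W=o(\lambda),\qquad K=O(\lambda),\qquad \bar v=O(\lambda). \tag{11}$$

### Step 3. The jet converges to the cylinder

We now know that $\sup_A|v|\to0$. By (4), $\inf_{\partial A}v\le v\le0$ on $S$. The maximum principle gives $\sup_J|v|\to0$.

Let $X(t)$ be a surface streamline starting on the rim. By (4), $\int_0^t|w|^2=2v(X(t))-2v(X(0))$. Therefore
$$|X(t)-X(0)-te|\le o(1)\sqrt t,$$
uniformly over all streamlines. So on each bounded range of $z$, the surface $S$ lies in $\{|r-1|\le o(1)\}$. By connectedness, on that range $J$ contains $\{r<1-o(1)\}$. Being bounded there, it lies in $\{r<1+o(1)\}$.

### Step 4. The linear limit

Pass to a subsequence along which
$$\varepsilon/\lambda\to\sigma,\qquad(1-U)/\lambda\to a_0,\qquad(e-e_3)/\lambda\to(\tau,0).$$
Then $\sigma+|a_0|+|\tau|=1$.

For $z\ge-3$, the function $v/\lambda$ is bounded above. It has bounded mean on $A$, and its Neumann data on $\Sigma$ converge. Apply Harnack's inequality and Schauder estimates, in the interior and for the Neumann problem. A subsequence converges locally in $C^1$, in $\mathcal C$ and up to the wall $\{r=1,z<0\}$, to a harmonic function $v_0$. The estimates extend upstream, because $\varphi-Uz$ is bounded on $\{z\le-2\}$ by its values on $\{z=-2\}$.

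We claim that $v_0$ is bounded for $z\ge-3$, vanishes on $\{r=1,z>0\}$, and tends to $0$ as $z\to\infty$.

Extended by zero, $v^+/\lambda$ and $p^-/\lambda$ are uniformly bounded subharmonic functions in $\{z>0\}$. Locally in $z$ they vanish for $r>1+o(1)$. A boundary barrier and (4) therefore show that $v_0^+$ and $(\partial_zv_0)^+$ tend to zero at $\{r=1,z>0\}$. By (2) and (5), both are $O((1+|z|)^{-2})$ for $z\ge-3$. Hence $v_\infty(x)=\lim_{z\to\infty}v_0(x,z)$ exists in $[-\infty,0]$, and
$$v_0(x,z)\ge v_\infty(x)-\int_z^\infty(\partial_zv_0)^+ .$$
By dominated convergence, the claim follows once we show that $v_\infty=0$ almost everywhere.

For $t\ge3$, multiply the first identity in (7) by the function of $s$ that rises linearly from $0$ to $1$ on $[t,t+1]$, and integrate. This gives
$$-\int_{J\cap\{t<s<t+1\}}v\ \le\ W+\int_{J\cap\{s>t\}}h^-+K\sup_J|v|\ \le\ o(\lambda)+\frac{C\varepsilon}t .$$
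Here we used (2), (11) and $\int_{J\cap\{s>t\}}(1-h)s^{-2}=\pi U/t$. By (5) and Fatou's lemma, $\int_{\mathcal C\cap\{t<z<t+1\}}v_0^-\le C/t$. Letting $t\to\infty$ proves the claim.

Thus $\chi=v_0+\tau\cdot x$ is harmonic in $\mathcal C$ and bounded near the rim. On $\{r=1\}$ it satisfies
$$\partial_r\chi=\sigma\eta_z\quad(z<0),\qquad\chi=\tau\cdot x\quad(z>0). \tag{12}$$
Moreover $\chi+a_0z$ is bounded upstream. By separation of variables, $\nabla\chi\to-a_0e_3$ as $z\to-\infty$ and $\nabla\chi\to(\tau,0)$ as $z\to+\infty$, both exponentially.

Each real Fourier coefficient $f(r,z)$ of $\chi$ is a bounded solution of a planar mixed problem near $(1,0)$. A point has zero capacity in the plane, so $f$ is in $H^1$ there. The expansion at a Dirichlet–Neumann junction on a straight boundary [10, Chapters 4 and 5] gives
$$f=\nu\,\varrho^{1/2}\sin(\vartheta/2)+f_1,\qquad f_1\in W^{2,3}\subset C^1. \tag{13}$$
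Here $\nu$ is a constant, and $(\varrho,\vartheta)$ are polar coordinates at $(1,0)$ with $\vartheta=0$ on the Dirichlet side.

### Step 5. No force concentrates at the rim

Fix $0<t<1$ and integrate the last identity in (7) over $\Omega\cap\{z>-t\}$:
$$\int_{\Sigma\cap\{z>-t\}}p\,X_\perp\cdot n=\int_{\Omega\cap\{z>-t\}}(|w_\perp|^2+|w|^2)+\int_{z=-t}(Te_3\cdot X_\perp+2vu_3).$$
By (6) and (11), the volume integral is at most $Ct\lambda+o(\lambda)$. The last integral, divided by $\lambda$, tends to
$$\int_{r<1}(x\cdot\nabla_xv_0+2v_0)\,dx=\int_0^{2\pi}v_0(1,\theta,-t)\,d\theta .$$
This tends to zero with $t$, by (13) for the zeroth coefficient. Since $X_\perp\cdot n\ge1/2$ and $p\ge-C\varepsilon$, we obtain
$$\lim_{t\to0}\ \limsup_{j\to\infty}\ \frac1\lambda\int_{\Sigma\cap\{z>-t\}}|p|=0 .$$
Away from the rim, $p/\lambda\to-\chi_z$ and $n_3/\lambda\to-\sigma\eta_z$ on the wall. So $\chi_z$ is integrable on the wall near the rim. We may divide (3) by $\lambda^2$ and pass to the limit:
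$$\frac\pi2(a_0^2+|\tau|^2)=\sigma\int_{-1}^0\!\int_0^{2\pi}\eta_z\,\chi_z(1,\theta,z)\,d\theta\,dz . \tag{14}$$
In particular $\sigma>0$.

### Step 6. The limit problem is overdetermined

The field $\frac12|\nabla\chi|^2e_3-\chi_z\nabla\chi$ is divergence free. Its flux through the section at height $z$ is
$$\mathcal E(z)=\tfrac12\int_{r<1}(|\nabla_x\chi|^2-\chi_z^2).$$
For $z\ne0$ we have $\mathcal E'(z)=\int_{r=1}\chi_z\chi_r\,d\theta$. By (12) and the behaviour at the two ends,
$$\mathcal E(0+)=\frac\pi2|\tau|^2,\qquad\mathcal E(0-)=-\frac\pi2a_0^2+\sigma\iint\eta_z\chi_z .$$
So (14) says that $\mathcal E$ has no jump at $0$.

The same formulas hold for each real Fourier mode. The jumps of the modes add up to the total jump, because the Fourier series of $\eta_z$ converges uniformly. The jump of one mode is its limiting flux through a thin half-torus around the rim. By (13), this equals $\pi\nu^2/8$ times the integral of the squared angular factor, with the same sign for every mode. Hence every coefficient $\nu$ vanishes.

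Let $m\ge2$. The Fourier coefficient $\chi_m$ is now $C^1$ up to the rim. So $f=\partial_z\chi_m$ is a bounded, exponentially decaying solution of the mixed problem with $\partial_rf=\sigma\eta_m''$ for $z<0$ and $f=0$ for $z>0$. As before, $f$ is in $H^1$. Green's identity for $f$ and $G_m$ gives
$$\sigma\Lambda_m(\eta)=\int_{-\infty}^0f(1,z)\,dz=\chi_m(1,0)-\chi_m(1,-\infty)=0 .$$
The last equality holds because $\tau\cdot x$ has no modes with $m\ge2$. Since $\sigma>0$, Theorem 1 follows. ∎

## 4. Proof of Theorem 2

In this section all constants are absolute. Place the origin in $A$. Write $u=(u',u_3)$, and define $h$ and $F$ with $e=e_3$. Put
$$g=u_3|_A,\qquad Q=\int_Ag,\qquad M=\int_A(g^2+p),\qquad E=Q-M=\int_AF_3 .$$
Thus $Q$ is the discharge and $M$ is the thrust. We show that a narrow jet has small $E$, while a thin hole forces $E$ to be large.

### 4.1. The reservoir

We first show that $|u|\le1$. Let $f=(|u|^2-1)^+$, extended by zero above the wall. Since $\varphi|_N$ reflects evenly across the wall, $f(x,z)+f(x,-z)$ is bounded and subharmonic off the rim. The rim has finite length, so it is polar and hence removable. The function vanishes on $\{z=0\}$ outside a disc, so it tends to zero at infinity. It therefore vanishes identically. Consequently
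$$0\le p\le\min(h,\tfrac12),\qquad T\ge0,\qquad\det T\ge p^2/2 .$$

In $N$, the function $u_3$ is the Poisson integral of $g$. After adding a constant,
$$\varphi(X)=\frac1{2\pi}\int_A\frac{g(y)\,dy}{|X-y|},\qquad|\varphi|\le R\qquad(z\le0).$$
On each horizontal plane, $u'$ is the Riesz transform of $u_3$, up to sign. Put
$$L=\int_N|u|^2=\frac1{2\pi}\iint\frac{g(x)g(y)}{|x-y|}\,dx\,dy .$$
Symmetrize the kernel of $u'$ at depth $t$ in $x$ and $y$, and let $t\to0$. This gives
$$\int_Ag\,u'=0,\qquad-\int_Ag\,x\cdot u'=\frac L2 . \tag{15}$$
By Plancherel's theorem, $\int_A|u'|^2\le\int_Ag^2$. Also, the equilibrium measure minimizes energy among signed measures of given mass. Hence
$$M=\frac12\int_A(1+g^2-|u'|^2)\ge\frac{|A|}2,\qquad L\ge\frac{Q^2}{2\pi\operatorname{cap}\bar A}. \tag{16}$$
Testing the capacity with the uniform measure on $A$ gives $H\le2\pi R$.

### 4.2. Weighted identities

Let $\psi=\varphi+2R$. We claim that $\psi\ge|X|$ in $J$. This holds on $\bar A$, and hence on $S$ by following streamlines.

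Let $e\ne\pm e_3$ be a unit vector, and extend $(e\cdot X-\psi)^+$ by zero outside $J$. This function is subharmonic. By (J3) it is supported in the closure of the wedge $\{z>0,\ e\cdot X>\inf\psi\}$, whose angle is less than $\pi$. It is bounded by the distance to the edge of the wedge. The Phragmén–Lindelöf principle shows that it vanishes, which proves the claim.

For $0<k\le1/R$ put
$$\zeta=e^{-k\psi},\qquad K_k=\int_J\zeta h,\qquad P_k=\int_J\zeta p .$$
The definition of $P_k$ is also used for larger $k$. Since $\zeta\le e^{-k|X|}$, all multipliers below are admissible in (1). Taking $a=\int_\psi^\infty t^ie^{-kt}dt$ for $i=0,2$ gives
$$\lim_{k\to0}k\int_J\zeta|u|^2=Q,\qquad k^3\int_J\zeta|u|^2\psi^2\le2|A| . \tag{17}$$
Taking $b=\zeta X$ gives
$$\int_J\zeta(1+p)=k\int_J\zeta(1-p)\,u\cdot X-\int_A\zeta g\,x\cdot u' . \tag{18}$$
By (17), the right side is at most $\frac12\int_J\zeta+|A|/k+R|A|$. Therefore
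$$K_k\le2\int_J\zeta\le8|A|/k . \tag{19}$$

For a smooth $\Psi$ whose derivatives grow at most polynomially, add the two identities (1) with $a=k\zeta\Psi$ and $b=\zeta\nabla\Psi$:
$$\int_J\zeta\big(T:D^2\Psi+kp\,u\cdot\nabla\Psi-k^2|u|^2\Psi\big)=-\int_A\zeta\big(Te_3\cdot\nabla\Psi+kg\Psi\big). \tag{20}$$
Take $\Psi=q:=|x|^2/2$. Then $T:D^2q=1-u_3^2\le2h$. The other two terms on the left sum to at most $p^2/2\le h$. On $A$ we have $|\zeta-1|\le3kR$. So (15) gives
$$L/2\le3K_k+4kR^2|A| . \tag{21}$$

### 4.3. A jet from a sparse hole carries little pressure

Call $A$ **$(\delta,\ell)$-sparse** if $|A\cap B|\le\delta|B|$ for all discs $B$ of radius $\ell$. Averaging then gives $|A\cap B|\le4\delta|B|$ for all larger discs.

We use three standard facts about the Monge–Ampère measure of a convex function. On a ball, the Dirichlet problem has a convex solution for any finite measure and any continuous boundary data. The measure is weakly continuous under locally uniform convergence. For these two facts see [11, Chapter 1]. Finally, its density is almost everywhere the determinant of the pointwise Hessian [14, §4].

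**Lemma 4.** *Let $A$ be $(\delta,\ell)$-sparse, and let $f\ge0$ have finite integral $\mu$ over $\{z>-\ell\}$. There is $\Theta\ge0$ on this half-space such that $q-\Theta$ is convex and, almost everywhere,*
$$\det D^2(q-\Theta)=f,\quad|\nabla_x\Theta|^2\le2\Theta,\quad0\le\Theta_z\le\frac\Theta{z+\ell},\quad\pi\Theta^2\le\mu(z+\ell).$$
*Moreover $\int_A\Theta\le\ell^2|A|+32\delta\ell\mu$.*

*Proof.* Exhaust the half-space by balls $B_n$. Solve $\det D^2\Psi_n=f$ in $B_n$ with $\Psi_n=q$ on $\partial B_n$. Convexity along vertical chords gives $\Theta_n:=q-\Psi_n\ge0$. For $y\in\mathbb R^2$ define
$$\sigma_n(y)=\sup_{X\in B_n}\frac{\big(\Theta_n(X)-|x-y|^2/2\big)^+}{z+\ell}.$$
Suppose $0<t<\sigma_n(y)$. The affine function $x\cdot y-|y|^2/2-t(z+\ell)$ lies below $\Psi_n$ on $\partial B_n$ and above it somewhere inside. So $(y,-t)$ is a subgradient of $\Psi_n$ at an interior point. Hence $\int\sigma_n\le\mu$. Keeping a single $X$ in the supremum gives $\pi\Theta_n^2\le\mu(z+\ell)$.

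A subsequence of $\Theta_n$ therefore converges locally uniformly to a solution $\Theta$. By Fatou's lemma, the corresponding function $\sigma$ satisfies $\int\sigma\le\mu$. The function $\Theta$ is nonnegative, is concave in $z$, and vanishes at $z=-\ell$. This gives the bounds on $\Theta_z$. The bound on $\nabla_x\Theta$ follows from $\Theta\ge0$ and $D_x^2\Theta\le I$.

For $t\ge\ell^2$, choose a maximal $2\sqrt t$-separated subset of $A_t=\{x\in A:\Theta(x,0)>t\}$. The discs of radius $2\sqrt t$ about its points cover $A_t$. The discs of radius $\sqrt t$ are disjoint, and $\ell\sigma>t/2$ on them. Sparseness gives
$$|A_t|\le16\delta\,|\{\ell\sigma>t/2\}|.$$
Integrating in $t$ proves the last assertion. ∎

**Lemma 5.** *If $A$ is $(\delta,\ell)$-sparse and $k\le1/\max(R,\ell)$, then*
$$P_{3k/2}\le C\big(\delta+k|A|/\ell\big)^{1/2}\big(K_k+\ell|A|\big).$$

*Proof.* Write $P=P_{3k/2}$. We may assume $P>0$. For $0<\mu\le\ell/k^2$, apply Lemma 4 with
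$$f=(\mu/P)\,\zeta^{3/2}p\,\mathbf 1_J .$$
Let $\tilde\Theta$ be a mollification of $\Theta$ at a scale below $\ell/2$. On $\{z\ge0\}$ we have
$$|\nabla_x\tilde\Theta|^2\le2\tilde\Theta,\qquad0\le\tilde\Theta_z\le\min(2\tilde\Theta/\ell,\,1/k).$$
Consequently
$$kp\,u\cdot\nabla\tilde\Theta-k^2|u|^2\tilde\Theta\le p^2/2+p\le2h .$$
Now (20) with $\Psi=-\tilde\Theta$ gives
$$\int_J\zeta\,T:D^2(q-\tilde\Theta)\le4K_k+C\int_A(\ell+\tilde\Theta/\ell).$$
For positive semidefinite $3\times3$ matrices, $T:D\ge3(\det T\det D)^{1/3}$. Remove the mollification by Fatou's lemma, and use $\det T\ge p^2/2$. We obtain
$$\mu^{1/3}P^{2/3}\le C(K_k+\ell|A|+\delta\mu).$$
Finally choose $\mu=(K_k+\ell|A|)/(\delta+9k|A|/\ell)$. This is admissible by (19). ∎

Every $A$ is $(k^2|A|,1/k)$-sparse. Applying Lemma 5 and letting $k\to0$ shows that every jet satisfies
$$\int_Jp\le C|A|^{3/2}. \tag{22}$$

### 4.4. The opening angle controls $E$

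**Lemma 6.** *We have $E\ge0$. If $J$ lies, outside a bounded set, in a cone of half-angle $\alpha\le\pi/2$, then $E\le Q(1-\cos\alpha)$.*

*Proof.* All limits are as $k\to0$. By (17) and (22), $k\int_J\zeta\to Q$. For a unit vector $e$, take $b=\zeta e$ in (1). With (15) and (22) this gives
$$k\int_J\zeta\,u\cdot e\to M\,e\cdot e_3 .$$
In particular $kK_k\to E$, so $E\ge0$. Taking $a=\zeta\,e\cdot X$ in (1) then gives
$$k^2\int_J\zeta|u|^2\,e\cdot X\to M\,e\cdot e_3\le M.$$
Next, $(1-p)\,u\cdot X\le(|u|^2+2p)|X|$ and $k|X|\zeta\le1$. So (18) and (22) imply
$$\liminf k^2\int_J\zeta|u|^2|X|\ge Q .$$
If $e$ is the axis of the cone, then $e\cdot X-|X|\cos\alpha$ is bounded below on $J$. The last two displays give $M\ge Q\cos\alpha$. ∎

By (16) and Lemma 6,
$$|A|/2\le Q\le|A|,\qquad L\ge|A|H/(8\pi). \tag{23}$$

### 4.5. The energy inequality

**Lemma 7.** *If $A$ is $(\delta,\ell)$-sparse and $k\le1/\max(R,\ell)$, then*
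$$K_k\le2E/k+C\big(P_k+\ell|A|+\delta^2L\big).$$

*Proof.* Reflect the reservoir potential into the jet. For $z\ge0$ put
$$\tilde\varphi(x,z)=\varphi(x,-z-\ell),\qquad\tilde u=\nabla\tilde\varphi,\qquad a=e^{-k(\varphi-\tilde\varphi)}.$$
Then $\zeta\le a\le C\zeta$ in $J$, and $|a-1|\le Ck\ell$ on $A$. Integrating $\operatorname{div}(aF)$ gives
$$\int_Ja\,F\cdot(u-\tilde u)=\frac1k\int_AaF_3\le\frac Ek+C\ell|A| .$$
Pointwise, since $0\le h\le2$,
$$F\cdot(u-\tilde u)=h(1-2p-u\cdot\tilde u)-p(u_3-\tilde u_3)\ge\tfrac12h-6p-32|\tilde u|^4 .$$
Summing the Poisson kernel over dyadic annuli shows that $|u_3|\le C\delta$ for $z\le-\ell$. The Riesz transforms are bounded on $L^4(\mathbb R^2)$, so
$$\int_J|\tilde u|^4\le C\int_{z<-\ell}u_3^4\le C\delta^2L .$$
Combining these estimates proves the lemma. ∎

### 4.6. Conclusion

Let $A$ be $(\delta,\ell)$-sparse with $\ell=\delta H$. For small $\delta$ we have $\ell\le R$, and hence $|A|\le4\pi\delta R^2$. Put $k_0=\ell/R^2$. Then $k_0\le1/R$ and $k_0|A|/\ell\le4\pi\delta$.

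By (19), the quantity $Y=\sup_{0<k\le k_0}kK_k$ is finite. For $k\le k_0$, apply Lemma 7 with parameter $k$ and Lemma 5 with parameter $2k/3$. Taking the supremum gives
$$Y\le2E+C\sqrt\delta\,Y+Ck_0(\ell|A|+\delta^2L).$$
For small $\delta$ the term $C\sqrt\delta\,Y$ can be absorbed. Inserting the result into (21) with $k=k_0$ yields
$$L\le CE/k_0+C\delta H|A|+C\delta^2L .$$
By (23), the last two terms can be absorbed once $\delta$ is a sufficiently small absolute constant. Hence
$$E\ge ck_0L\ge c'|A|H^2/R^2 .$$
If $J$ lies in a cone of half-angle $\alpha$ outside a bounded set, Lemma 6 gives $E\le|A|\alpha^2/2$. So $\alpha\ge c''H/R$. ∎

## 5. Injection into a moving stream

In three dimensions a stream can pass around the injected fluid, so the interface may detach from the whole rim with bounded velocity. For a hole in a thin plate, a momentum balance of the kind used for induced drag then excludes a uniform far field, whatever the shape of the hole.

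Let $N=\{z<0\}$ and let $A$ be any bounded open Lipschitz set. Suppose that a $C^1$ surface $S$ divides $\{z>0\}$ into the injected fluid $J$, with $N\cup A\cup J$ open, and an outer fluid. Let $u^-$ and $u^+$ be their velocities, with the densities scaled out as in [5].

Assume that $u^\pm$ are bounded gradients of harmonic functions. Assume that they are continuous up to $S$ and up to almost every point of the plate, and are tangent there. As before, $u^-\to0$ at infinity in $N$. Continuity of pressure reads
$$|u^-|^2-|u^+|^2=V^2-U^2\quad\text{on }S,\qquad U,V>0.$$

**Proposition 8.** *If $Q=\int_Au_3^->0$, it is impossible that $J$ stays within bounded distance of the $x_1$-axis while $u^+\to Ue_1$ and $u^-\to Ve_1$ at infinity in $\{z>0\}$.*

*Proof.* In $J$ put $w=u^--Ve_1$ and $p=(V^2-|u^-|^2)/2$. In the outer fluid use $u^+$ and $U$ instead. Then $p$ is continuous across $S$. So the field
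$$w_1u+pe_1=w_1w-\tfrac12|w|^2e_1$$
is divergence free in $\{z>0\}$ in the sense of distributions. Its length is $|w|^2/2$. Its flux through $\{z=0\}$ is $-VQ$, by the first identity in (15). Hence $\int|w|^2\ge2VQ$ on almost every large hemisphere. We obtain a contradiction by showing that $\int_{B_\rho\cap\{z>0\}}|w|^2=o(\rho)$.

Let $\hat w=w/V$ in $J$ and $\hat w=w/U$ in the outer fluid. Extend $\hat w$ by mirror symmetry in $\{z=0\}$. Its divergence is the surface density $2u_3^-/V$ on $A$. Outside a tube about the $x_1$-axis, $\hat w=\nabla\chi$ for a single-valued $\chi$.

Extend $\chi$ into the tube by interpolating, with a cut-off, to its values on a fixed exterior line parallel to the axis. Then $\nabla\chi$ is bounded and tends to zero at infinity. The same holds for $f=\nabla\chi-\hat w$, which is supported in a tube. By Liouville's theorem,
$$\nabla\chi=\nabla\Delta^{-1}\operatorname{div}f+\nabla\chi_0,$$
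where $\chi_0$ is a single-layer potential of finite energy. The operator $\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^2$ and has kernel $O(|X|^{-3})$. So the part of $f$ outside $B_{2\rho}$ contributes $O(\rho^{-2})$ on $B_\rho$. Therefore
$$\int_{B_\rho}|\hat w|^2\le C\int_{B_{2\rho}}|f|^2+C=o(\rho).\qquad∎$$

The plane flows of [5, 8] allow unbounded velocity at the trailing edge of the slot. Proposition 8 does not cover three-dimensional flows with such a singularity.
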